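\documentclass{amsproc}

\usepackage{amsmath,amssymb}
\usepackage{enumitem}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{introques}{Question}
\renewcommand{\theintroques}{\Alph{introques}}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\JJ}{\mathbb{J}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\GK}{\operatorname{GKdim}}

\begin{document}

\title{On Nichols algebras over $p$-groups in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

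\begin{abstract}
We classify the Yetter--Drinfeld modules over all finite $p$-groups whose
Nichols algebras are finite-dimensional, over an algebraically closed field of
characteristic $p\ge 5$. This determines the infinitesimal braidings of the
pointed Hopf algebras of dimension $p^n$ for every $n$. The answer is given in
terms of Cartan matrices of finite type. Each such matrix yields a sum of Jordan
planes whose Nichols algebra has dimension $p^{2|\Phi^+|}$, and all other
examples arise from these by repeatedly adjoining one-dimensional summands. In
particular, the Nichols algebra of a unipotent Jordan block of size at least
three has infinite Gelfand--Kirillov dimension.
\end{abstract}

\maketitle

\section{Introduction}

Pointed Hopf algebras include group algebras, restricted enveloping algebras and
small quantum groups. Such a Hopf algebra $H$ determines a Yetter--Drinfeld
module $V$ over its group of group-like elements, called its infinitesimal
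braiding. If $H$ is finite-dimensional, so is the Nichols algebra $\B(V)$. The
lifting method of Andruskiewitsch and Schneider \cite{AS02} therefore begins by
asking for all $V$ with $\dim\B(V)<\infty$.

Over a finite abelian group in characteristic zero every braiding is diagonal,
and this first step was completed by Heckenberger \cite{He09}. Diagonal braidings
can also be treated by root systems in characteristic $p>0$ (see, e.g.,
\cite{HW15}). Pointed Hopf algebras of dimension $p^n$ in characteristic $p$ lie
at the opposite extreme. Their group-like elements form a $p$-group and act
unipotently, so the only diagonal braiding that occurs is the flip. These Hopf
algebras have been studied one dimension at a time; see \cite{WW14} for $p^2$,
\cite{NW18} for $p^3$, and \cite{Xi26} for recent work in dimension $16$. The
basic nondiagonal braidings are the following.

\begin{deff}\cite{CLW09,AAH21a}
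The \emph{unipotent block} $\mathcal V(\ell)$ is the vector space with basis
$x_1,\dots,x_\ell$ and braiding $c(u\otimes v)=gv\otimes u$, where
\[
gx_1=x_1,\qquad gx_i=x_i+x_{i-1}\quad (2\le i\le \ell).
\]
\end{deff}

Cibils, Lauve and Witherspoon \cite{CLW09} proved that $\B(\mathcal V(2))$, the
restricted Jordan plane, has dimension $p^2$ for odd $p$. Andruskiewitsch,
Angiono and Heckenberger studied sums of blocks and one-dimensional modules in
characteristic zero \cite{AAH21a}, and showed in \cite{AAH21b} that many of their
examples of finite Gelfand--Kirillov dimension have finite-dimensional
counterparts in characteristic $p$. Negative results do not transfer in the same
way, because a Nichols algebra can shrink under reduction modulo $p$. To our
knowledge, even the first of the following two questions has remained open.

\begin{introques}\label{QA}
In characteristic $p$, is $\B(\mathcal V(\ell))$ finite-dimensional for some
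$\ell\ge3$?
\end{introques}

\begin{introques}\label{QB}
In characteristic $p$, which Yetter--Drinfeld modules over finite $p$-groups have
finite-dimensional Nichols algebras?
\end{introques}

We answer both questions for $p\ge5$. The answer involves the following family.

\begin{deff}\label{def:JC}
Let $C=(c_{ij})$ be a $\theta\times\theta$ Cartan matrix of finite type, where
$\theta\ge0$. A Yetter--Drinfeld module $V$ is of \emph{Jordan--Cartan type} $C$
if its nonzero homogeneous components are $V_{g_1},\dots,V_{g_\theta}$, the $g_i$
commute, and each $V_{g_i}$ has a basis $x_i,x_i'$ with
\[
g_jx_i=x_i+c_{ij}x_i',\qquad g_jx_i'=x_i'\qquad(1\le i,j\le\theta).
\]
\end{deff}

Our main result, Theorem \ref{thm:main}, says that $\B(V)$ is finite-dimensional
exactly when three conditions hold. The degrees occurring in $V$ must commute, and
$(g-1)(g'-1)V$ must vanish for any two of them. Finally, repeatedly splitting off
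one-dimensional summands, each time shrinking the group to the one generated by
the remaining degrees, must leave a module of Jordan--Cartan type. The answer to
Question \ref{QA} is therefore negative. We do not treat $p=2,3$, nor the later
steps of the lifting method.

The first part of the paper shows that these conditions are necessary. In
Section \ref{sec:Lie} we degenerate the braiding to the flip and keep the
first-order term. As in Drinfeld's classical limit \cite{Dr87}, this term defines
a graded Lie algebra, which is finite-dimensional whenever $\B(V)$ has finite
Gelfand--Kirillov dimension. In Section \ref{sec:finite} we study this Lie algebra
using the theorem of Weisfeiler and Kac \cite{WK71} on contragredient Lie
algebras.

The second part shows that the conditions are sufficient. In Section
\ref{sec:examples} we obtain the modules of Jordan--Cartan type as reductions
modulo $p$ of diagonal braidings of type $C\oplus C$. This extends the familiar
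description of the Jordan plane as a limit of quantum planes. We have not seen
these examples in the literature when $C$ is indecomposable of rank at least two.
One-dimensional summands are handled by means of a commutative subalgebra of
$\B(V)$; compare the description of the double of the restricted Jordan plane as
an abelian extension in \cite{AP21}. Section \ref{sec:answer} combines the two
parts, using a theorem of Heckenberger and Vendramin \cite{HV17} to exclude
noncommuting degrees.

\section{Preliminaries and background}

Throughout, $\kk$ is an algebraically closed field of characteristic $p\ge5$, and
$G$ is a finite $p$-group. We refer to \cite{AS02} for the facts on Nichols
algebras recalled here.

A \emph{Yetter--Drinfeld module} over $G$ is a $\kk G$-module
$V=\bigoplus_{g\in G}V_g$ with $g'V_g=V_{g'gg'^{-1}}$. All our Yetter--Drinfeld
modules are finite-dimensional. The braiding is $c(u\otimes v)=gv\otimes u$ for
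$u\in V_g$. The \emph{support} of $V$ is $\{g\mid V_g\ne0\}$. We write $G_V$ for
the subgroup it generates and $I_V$ for the augmentation ideal of $\kk G_V$,
which is nilpotent.

The \emph{Nichols algebra} is the graded braided Hopf algebra
$\B(V)=T(V)/J(V)$, where $J(V)\cap V^{\otimes m}$ is the kernel of the quantum
symmetrizer. It depends only on $c$, and its formation commutes with field
extensions. If $U\subseteq V$ is a graded subspace stable under $G_U$, then $U$
generates a copy of $\B(U)$ in $\B(V)$. The braided adjoint action of $\B(V)$ on
itself is given by $\ad_c(x)u=xu-(gu)x$ for $x\in V_g$.

For $f\in V^*$, the coproduct of $T(V)$ yields two skew derivations. For
$v_i\in V_{g_i}$ they are
\begin{align}
\partial^L_f(v_1\cdots v_m)&=\sum_i f(g_1\cdots g_{i-1}v_i)\,
 v_1\cdots\widehat{v_i}\cdots v_m,\label{eq:dL}\\
\partial^R_f(v_1\cdots v_m)&=\sum_i f(v_i)\,v_1\cdots v_{i-1}\,
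 g_i(v_{i+1}\cdots v_m).\label{eq:dR}
\end{align}
Both preserve $J(V)$. A homogeneous element of $\B(V)$ of positive degree that is
killed by every $\partial_f^R$ is zero.

Next we recall a construction of Kac \cite[Ch.~I, \S2]{Kac68}, which works over
any field. A \emph{local Lie algebra} $\fd_{-1}\oplus\fd_0\oplus\fd_1$ consists
of a Lie algebra $\fd_0$, two $\fd_0$-modules $\fd_{\pm1}$, and a
$\fd_0$-equivariant bracket $\fd_{-1}\otimes\fd_1\to\fd_0$. The Lie algebra
generated by these spaces subject to these brackets is
\[
\widetilde\fd=L(\fd_{-1})\oplus\fd_0\oplus L(\fd_1),
\]
where $L(W)=\bigoplus_{m\ge1}L_m(W)$ is the free Lie algebra on $W$. The
\emph{minimal} Lie algebra $\fd=\bigoplus_{m\in\Z}\fd_m$ is the quotient of
$\widetilde\fd$ by the largest graded ideal meeting the local part trivially. We
put $\fd_+=\bigoplus_{m\ge1}\fd_m$. An element $u\in L_m(\fd_1)$ vanishes in
$\fd$ if and only if all of its \emph{contractions}
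\[
[f_1,[f_2,\dots[f_{m-1},u]\dots]]\in\fd_1\qquad(f_i\in\fd_{-1})
\]
are zero.

Let $A=(A_{ij})$ be a square matrix over $\kk$. A \emph{Chevalley system of type
$A$} in a Lie algebra is a family of elements $e_i,f_i,H_i$, with all
$e_i\neq0$, such that
\begin{equation}\label{eq:Chev}
[e_i,f_j]=\delta_{ij}H_i,\qquad [H_i,e_j]=A_{ij}e_j,\qquad
[H_i,f_j]=-A_{ij}f_j.
\end{equation}
These relations imply $[H_i,H_j]=0$. They define a local Lie algebra with basis
$\{f_i,H_i,e_i\}$, whose minimal Lie algebra is the \emph{contragredient Lie
algebra} $\fg(A)$.

We call $A$ \emph{classical} if it is obtained from a Cartan matrix of finite
type by reducing modulo $p$ and multiplying the rows by nonzero scalars. In a
Cartan matrix of finite type, $4-c_{ij}c_{ji}\in\{1,2,3,4\}$ for $i\ne j$. Hence
\begin{equation}\label{eq:minors}
\text{the principal minors of size $1$ and $2$ of a classical matrix are
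nonzero.}
\end{equation}

\begin{thm}[\cite{WK71}; see also \cite{BGL09}]\label{thm:WK}
Let $p\ge5$. Suppose that $A$ has no zero row and that $A_{ij}=0$ if and only if
$A_{ji}=0$. If $\fg(A)$ is finite-dimensional, then $A$ is classical.
\end{thm}

We need a version of this theorem without the symmetry assumption.

\begin{lem}\label{lem:Chev}
Suppose that a Lie algebra contains a Chevalley system of type $A$ whose elements
$e_i$ generate a nilpotent subalgebra. If $A$ has no zero row, then $A$ is
classical.
\end{lem}

\begin{proof}
Since no row is zero, each $H_i$ is nonzero. Applying $\ad f_i$ then shows that
the $e_i$ are linearly independent. Every sufficiently long Lie word in the $e_i$
vanishes, and so do its contractions. These contractions are linear combinations
of the $e_i$ whose coefficients are determined by \eqref{eq:Chev}, so they vanish
in $\fg(A)$ too. Thus $\fg(A)_+$ is finite-dimensional, and by symmetry so is
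$\fg(A)$. If the zeros of $A$ are placed symmetrically, Theorem \ref{thm:WK}
finishes the proof.

Suppose instead that $A_{ij}\ne0=A_{ji}$. Put $e=[e_i,e_j]$ and
$f=A_{ij}^{-1}[f_i,f_j]$. Then
\[
[f_i,e]=-A_{ij}e_j,\qquad [e,f]=H_j,\qquad [e,f_l]=[e_l,f]=0\quad(l\ne i).
\]
Replacing $(e_i,f_i,H_i)$ by $(e,f,H_j)$ therefore gives another Chevalley
system. Its matrix is obtained from $A$ by replacing row $i$ by row $j$ and then
adding column $j$ to column $i$. This matrix has no zero row, and it has two equal
rows. By \eqref{eq:minors} it is not classical, so by the first paragraph its
zeros are not placed symmetrically. We can thus repeat the replacement
indefinitely. This produces nonzero Lie words of unbounded length in the original
$e_i$, contrary to nilpotency.
\end{proof}

\section{The Lie algebra of a unipotent braiding}\label{sec:Lie}

In this section we attach a graded Lie algebra to a Yetter--Drinfeld module with
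commuting support, and use it to bound the Nichols algebra from below. We begin
with the linear data on which it depends.

\begin{deff}
A \emph{datum} is a finite-dimensional vector space
$V=\bigoplus_{a\in\II}V_a$, with all $V_a\ne0$, together with commuting nilpotent
operators $n_a$ ($a\in\II$) that preserve every $V_b$. It is \emph{graded} if
each $V_b$ has a $\Z$-grading for which all the $n_a$ have degree $1$. A
\emph{subquotient} is a datum obtained by choosing a subset $\JJ\subseteq\II$
and, for each $a\in\JJ$, a nonzero subquotient of $V_a$ as a module over the
operators $n_b$ with $b\in\JJ$.
\end{deff}

Let $\pi_a:V\to V_a$ be the projections. We define a local Lie algebra with
$\fd_1=V$ and $\fd_{-1}=V^*$. Its degree zero part is abelian with basis
$\{h_a,\nu_a\}_{a\in\II}$. The elements $h_a$ and $\nu_a$ act on $V$ by $\pi_a$
and $n_a$, and on $V^*$ by the dual action. The remaining bracket is
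\begin{equation}\label{eq:local}
[f,v]=f(v)\,\nu_a+\sum_{b\in\II}f(n_bv)\,h_b\qquad(f\in V^*,\ v\in V_a).
\end{equation}
It is equivariant because all the operators $\pi_a$ and $n_b$ commute. We write
$\fd=\fd(V)$ for the minimal Lie algebra, and call the datum \emph{finite} if
$\dim\fd_+<\infty$. In that case $\fd_+$ is nilpotent, so Lemma \ref{lem:Chev}
applies to Chevalley systems in $\fd$ with all $e_i\in\fd_+$.

Extend the $n_a$ to derivations of $T(V)$. For $f\in V^*$, define an operator
$D_f$ on $T(V)$ by setting, for $v_i\in V_{a_i}$,
\begin{equation}\label{eq:D}
\begin{split}
D_f(v_1\cdots v_m)={}&\sum_i f(v_i)\,v_1\cdots v_{i-1}\,
 n_{a_i}(v_{i+1}\cdots v_m)\\
&-\sum_{j<i}f(n_{a_j}v_i)\,v_1\cdots\widehat{v_i}\cdots v_m.
\end{split}
\end{equation}

\begin{lem}\label{lem:D}
\begin{enumerate}[label=\rm{(\roman*)}]
\item If $u\in L_m(V)\subseteq T(V)$ and $m\ge2$, then $[f,u]=D_fu$ in
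$\widetilde\fd$.
\item Every subquotient of a finite datum is finite.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We compute in $U(\widetilde\fd)$, which contains $T(V)=U(L(V))$. Expand
$[f,v_1\cdots v_m]$ using \eqref{eq:local}. Move each $\nu_a$ to the far right
and each $h_b$ to the far left. For every $u\in T(V)$ this gives
\[
[f,u]=D_fu+\sum_a\partial_{f\pi_a}(u)\,\nu_a+\sum_bh_b\,\partial_{fn_b}(u),
\]
where $\partial_\psi$ is the ordinary derivation of $T(V)$ extending
$\psi:V\to\kk$. These derivations kill $L_m(V)$ for $m\ge2$.

(ii) Let $W/W'$ be a subquotient with index set $\JJ$. Any linear form on $W/W'$
is induced by some $f\in V^*$ vanishing on $W'$. On $T(W)$, formula \eqref{eq:D}
involves only the $n_b$ with $b\in\JJ$. So $D_f$ preserves $T(W)$ and induces the
corresponding operator on $T(W/W')$. By (i), if all contractions of $L_m(V)$
vanish, then so do those of $L_m(W/W')$.
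\end{proof}

Now let $V$ be a Yetter--Drinfeld module with $G_V$ abelian. Write its support as
$\{g_a\}_{a\in\II}$ and put $V_a=V_{g_a}$, which is $G_V$-stable. Choose
complements $V^j$ of $I_V^{j+1}V$ in $I_V^jV$ that are compatible with the
decomposition $V=\bigoplus V_a$. For the grading $V=\bigoplus_jV^j$ we can write
\[
g_a=1+\sum_{r\ge1}N_a^{(r)},\qquad \deg N_a^{(r)}=r.
\]
Conjugating $g_a$ by the operator that acts on $V^j$ as $t^j$ gives
\[
g_a(t)=1+\sum_{r\ge1}t^rN^{(r)}_a.
\]
These operators commute, and comparing coefficients of $t^2$ shows that the
operators $n_a=N_a^{(1)}$ commute. We thus obtain a graded datum, the
\emph{datum of $V$}. Under the identification of $V$ with
$\bigoplus_jI_V^jV/I_V^{j+1}V$, the operator $n_a$ is induced by $g_a-1$.
Consequently,
\begin{equation}\label{eq:square}
n_an_b=0\ \text{ for all }a,b\quad\Longleftrightarrow\quad I_V^2V=0,
\end{equation}
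and in that case $n_a=g_a-1$.

\begin{prop}\label{prop:limit}
Let $V$ be a Yetter--Drinfeld module with $G_V$ abelian. If $\GK\B(V)<\infty$,
then the datum of $V$ is finite. If $\dim\B(V)<\infty$, then $\dim\B(V)$ is a
power of $p$ and is at least $p^{\dim\fd_+}$.
\end{prop}

\begin{proof}
Let $c_t$ be the braiding defined by the operators $g_a(t)$. Over $\kk(t)$ it is
isomorphic to $c$, and at $t=0$ it is the flip. Let $\mathcal J$ be the
intersection of $T(V)[t]$ with the defining ideal of the Nichols algebra of $c_t$
over $\kk(t)$. Each homogeneous component of $T(V)[t]/\mathcal J$ is finitely
generated and torsion-free over $\kk[t]$, hence free.

Let $\mathcal J_0\subseteq T(V)$ be the image of $\mathcal J$ at $t=0$. By
freeness, $R=T(V)/\mathcal J_0$ has the same Hilbert series as $\B(V)$, and the
braided coproduct descends to $T(V)[t]/\mathcal J$. Therefore $R$ is an ordinary
graded Hopf algebra, generated by the primitive subspace $V$.

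Form the operators \eqref{eq:dL} and \eqref{eq:dR} with the $g_a(t)$. They
preserve $\mathcal J$ and agree at $t=0$. Hence
$t^{-1}(\partial^R_f-\partial^L_f)$ preserves both $T(V)[t]$ and $\mathcal J$.
Its value at $t=0$ is $D_f$, so $D_f\mathcal J_0\subseteq\mathcal J_0$. Since
$\mathcal J_0\cap V=0$, Lemma \ref{lem:D}(i) shows that all contractions of an
element of $\mathcal J_0\cap L_m(V)$ vanish. It follows that the Lie subalgebra
of $R$ generated by $V$ maps onto $\fd_+$.

This Lie subalgebra consists of primitive elements. Being primitively generated,
$R$ is the restricted enveloping algebra of its Lie algebra of primitive
elements. The second assertion now follows from the restricted PBW theorem.

If $\fd_+$ is infinite-dimensional, then $\fd_m\ne0$ for all $m\ge1$, so $R$ has
a nonzero primitive element $u_m$ of each degree $m\geq1$. The $2^r$ products
$u_{m_1}\cdots u_{m_s}$ with $m_1<\dots<m_s\le r$ are linearly independent and
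have degree at most $r(r+1)/2$. Hence $\GK\B(V)=\infty$.
\end{proof}

\section{The structure of finite data}\label{sec:finite}

In this section we derive necessary conditions for a datum to be finite. We first
consider the action of $n_a$ on its own component. Here the prime $5$ needs a
separate argument.

\begin{prop}\label{prop:rank}
In a finite datum, $n_a$ has rank at most $1$ on $V_a$ for every $a$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:D}(ii), it is enough to show that a datum with a single index
is not finite if its operator $n$ has Jordan type $(2,2)$ or $(3)$. We omit the
index.

For type $(2,2)$, take a basis $v_1,nv_1,v_2,nv_2$, and let $\varphi_i$ be the
coordinate function of $nv_i$. Then $[\varphi_i,v_j]=\delta_{ij}h$. So
$(v_i,-\varphi_i,h)_{i=1,2}$ is a Chevalley system whose matrix has all entries
equal to $1$. By Lemma \ref{lem:Chev} and \eqref{eq:minors}, the datum is not
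finite.

For type $(3)$, take a basis with $nx_3=x_2$, $nx_2=x_1$, $nx_1=0$, and let
$y_1,y_2,y_3$ be the dual basis. With $x_0=y_4=0$, we have
\begin{equation}\label{eq:J3}
[y_j,x_i]=\delta_{i,j}\,\nu+\delta_{i,j+1}\,h,\qquad
[\nu,x_i]=x_{i-1},\qquad[\nu,y_j]=-y_{j+1}.
\end{equation}

(i) Suppose $p\ge7$. Put $u_j=(\ad x_3)^jx_2$, which has degree $j+1$. From
\eqref{eq:J3} we get
\begin{gather*}
[y_2,u_1]=0,\qquad[y_2,u_2]=2u_1,\qquad[y_2,u_3]=5u_2,\\
[y_1,u_1]=-x_3,\qquad[y_1,u_2]=[y_1,u_3]=0.
\end{gather*}
Let $w=(\ad y_2)^3y_1$. In the expansion
\[
[w,u_3]=\sum_{i=0}^3(-1)^i\binom3i(\ad y_2)^{3-i}(\ad y_1)(\ad y_2)^iu_3,
\]
only the term $i=2$ survives, and it equals $-30h$.

The assignments $x_i\leftrightarrow y_{4-i}$, $h\mapsto-h$, $\nu\mapsto-\nu$
preserve the local brackets, so they define an automorphism $\omega$ of $\fd$.
Set
\[
e_1=u_3,\qquad f_1=w,\qquad e_2=\omega(w),\qquad f_2=\omega(u_3).
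\]
Then $e_i\in\fd_4$, $f_i\in\fd_{-4}$ and $[e_i,f_i]=30h$.

The local brackets are also homogeneous for a second grading, in which
$x_i$, $y_j$, $h$, $\nu$ have weights $3-i$, $j-2$, $0$, $1$. The elements
$e_1,f_1,e_2,f_2$ have weights $1,-1,3,-3$. Hence $[e_1,f_2]$ and $[e_2,f_1]$ are
elements of $\fd_0$ of weights $-2$ and $2$, so they vanish. We have found a
Chevalley system whose matrix has all entries equal to $120\ne0$. As before, the
datum is not finite.

(ii) Suppose $p=5$. The formula
\[
\{s^az^b,s^{a'}z^{b'}\}=(ba'-ab')\,s^{a+a'-1}z^{b+b'-1}
\]
defines a Poisson bracket on $\kk[s,z^{\pm1}]/(s^5)$. This bracket is homogeneous
for the grading $\deg s^az^b=b-a$. Let $\sigma=s^2z^2$. We have
\[
\{\sigma^jz^{-1},\sigma^iz\}=-2(i+j)(sz)^{2(i+j)-1},
\]
and $\{-sz,u\}=mu$, $\{\tfrac12s^3z^3,u\}=m\sigma u$ when $\deg u=m$. Hence
\[
x_{3-i}\mapsto\sigma^iz,\qquad y_{j+1}\mapsto\tfrac12\sigma^jz^{-1},\qquad
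h\mapsto-sz,\qquad\nu\mapsto\tfrac12s^3z^3\qquad(0\le i,j\le2)
\]
defines a homomorphism from $\widetilde\fd$ to this Poisson algebra.

Call an element \emph{good} if it is a nonzero multiple of some $s^az^b$ with
$1\le a\le4$. We claim that a good element has a good bracket with the image of
some $x_i$, and also with the image of some $y_j$. For $a\ge2$, use $z$ and
$z^{-1}$. For $a=1$, we have
\begin{align*}
\{s^2z^3,sz^b\}&=(3-2b)s^2z^{b+2}, & \{s^4z^5,sz^b\}&=b\,s^4z^{b+4},\\
\{s^2z,sz^b\}&=(1-2b)s^2z^{b}, & \{s^4z^3,sz^b\}&=(3-4b)s^4z^{b+2},
\end{align*}
and in neither row can both coefficients vanish. This proves the claim.

The image of $x_2$ is good. So for every $m$ there is an element of $L_m(V)$ with
good image, and one of its contractions also has good image. That contraction is
nonzero, and therefore $\fd_m\ne0$.
\end{proof}

\begin{prop}\label{prop:square}
In a finite graded datum, $n_an_b=0$ for all $a,b\in\II$.
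\end{prop}

\begin{proof}
Suppose not. Choose $c\in\II$ and homogeneous elements $v\in V_c$,
$\varphi\in V_c^*$ with $\varphi(n_an_bv)\ne0$. Let $\mathcal A$ be the unital
algebra generated by all the $n_d$, and put
\[
U=\mathcal Av\,/\,\{u\in\mathcal Av\mid\varphi(\mathcal Au)=0\}.
\]
Normalize the grading so that $v$ has degree $0$. Then
$U=U^0\oplus U^1\oplus U^2$, the form $\varphi$ vanishes on $U^0\oplus U^1$, and
the socle of $U$ is the line $U^2$.

By Proposition \ref{prop:rank}, the submodule $n_cU$ has dimension at most $1$,
so it lies in the socle. Since $n_cv\in U^1$, we get $n_cv=0$ in $U$, and hence
$n_cU=0$. In particular $a,b\ne c$. For $d\ne c$, choose a nonzero $x_d\in V_d$
killed by all the operators of the datum.

(i) Suppose that $n_a^2U=n_b^2U=0$, so that $a\ne b$. Pass to the subquotient
$U\oplus\kk x_a\oplus\kk x_b$, and let $y_a,y_b$ be the coordinate functions of
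$x_a,x_b$. Then $[\varphi,v]=0$ and $[y_d,x_d]=\nu_d$. For $d\in\{a,b\}$ put
$e_d=[v,x_d]$ and $f_d=[\varphi,y_d]$. We have $[\varphi,e_d]=0$ and
$[y_{d'},e_d]=-\delta_{dd'}n_dv$. Therefore
\[
[e_d,f_{d'}]=\delta_{dd'}[\varphi,n_dv],\qquad
[\varphi,n_av]=\lambda h_b,\qquad[\varphi,n_bv]=\lambda h_a,
\]
where $\lambda=\varphi(n_an_bv)\neq0$. This is a Chevalley system of type
$\left(\begin{smallmatrix}0&\lambda\\ \lambda&0\end{smallmatrix}\right)$, which
contradicts Lemma \ref{lem:Chev} and \eqref{eq:minors}.

(ii) Otherwise we may assume that $n_a^2U\ne0$. Pass to the subquotient with
index set $\{a,c\}$ and basis
\[
x=x_a,\qquad v,\qquad w=n_av,\qquad z=n_a^2v.
\]
Let $y,\psi,\chi$ be the coordinate functions of $x,w,z$. Since $n_c=0$, the
element $\nu_c$ is central. Moreover, the brackets among $v,w,z$ have zero
contractions, so they vanish in $\fd$. By \eqref{eq:local},
\[
[\psi,v]=[\chi,w]=h_a,\qquad[\psi,w]=\nu_c,\qquad[\chi,v]=[\psi,z]=0.
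\]

For a polynomial $F$ in two variables, write $Fx=F(\ad v,\ad w)x$. On such
elements $\ad\psi$ acts as $\partial/\partial v$ and $\ad\chi$ acts as
$\partial/\partial w$. Furthermore $[y,Fx]=F(\ad v,\ad w)\nu_a$. This equals $-w$
for $F=v$, equals $-z$ for $F=w$, and vanishes when $F$ is homogeneous of degree
at least $2$. Set
\[
e_1=v^3x,\qquad e_2=vw^2x,\qquad
f_1=(\ad\chi)(\ad\psi)^2y,\qquad f_2=(\ad\chi)^3y.
\]
Expand $\ad f_j$ as a sum of products of $\ad y$ with three derivatives, and
apply it to $e_i$. A term vanishes if at most one derivative acts before $\ad y$.
It also vanishes if all three do, since $\partial_w\partial_v^2$ and
$\partial_w^3$ kill both $v^3$ and $vw^2$. The remaining terms give
\begin{align*}
[f_1,e_1]&=6[\chi,-w]=-6h_a, & [f_1,e_2]&=4[\psi,-z]=0,\\
[f_2,e_1]&=0, & [f_2,e_2]&=6[\chi,-w]=-6h_a.
\end{align*}
This is a Chevalley system whose matrix has all entries equal to $6$, which is
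again a contradiction.
\end{proof}

\begin{prop}\label{prop:core}
Consider a finite datum with $n_an_b=0$ for all $a,b$. Suppose that no $V_a$ has
a one-dimensional direct summand as a module over the operators $n_b$. Then there
are a Cartan matrix $(c_{ab})$ of finite type and bases $x_a,x_a'$ of the spaces
$V_a$ such that $n_bx_a=c_{ab}x_a'$ and $n_bx_a'=0$.
\end{prop}

\begin{proof}
Call $(v,\varphi)\in V_a\times V_a^*$ \emph{active} if $\varphi(n_bv)\ne0$ for
some $b$. By hypothesis every $V_a$ has an active pair. Choose one,
$(v_a,\varphi_a)$, arbitrarily for each $a$, and put $A_{ab}=\varphi_a(n_bv_a)$.

Subtracting a multiple of a suitable $n_bv_a$ from $v_a$ does not change $A$, so
we may assume that $\varphi_a(v_a)=0$. By \eqref{eq:local}, the triples
$(v_a,-\varphi_a,\sum_bA_{ab}h_b)$ then form a Chevalley system of type $A$.
Hence $A$ is classical by Lemma \ref{lem:Chev}, and in particular $A_{aa}\ne0$.

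Since the active pairs were arbitrary, $\varphi(n_av)=0$ implies
$\varphi(n_bv)=0$ for all $v\in V_a$, $\varphi\in V_a^*$ and $b\in\II$. In other
words,
\[
n_bv\in\kk\,n_av\qquad(v\in V_a).
\]
Thus $n_a$ is nonzero on $V_a$, and has rank $1$ there by Proposition
\ref{prop:rank}. Choose $x_a\in V_a$ with $n_ax_a\ne0$. The span of $x_a$ and
$n_ax_a$ is a submodule. It has a complement inside $\ker n_a$, on which all the
$n_b$ vanish. By hypothesis this complement is zero. Finally, apply the first
part of the proof with $v_a=x_a$, and take for $x_a'$ the appropriate multiple of
$n_ax_a$.
\end{proof}

\section{Construction of finite-dimensional Nichols algebras}\label{sec:examples}

In this section we turn to sufficient conditions. We start with the modules of
Definition \ref{def:JC}. Every type $C$ occurs over the elementary abelian group
with basis $g_1,\dots,g_\theta$.

We use the following result from characteristic zero (see \cite{AS00}, which
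builds on work of Lusztig, Rosso and M\"uller). Let $(q_{ij})$ be a diagonal
braiding whose entries are $p$th roots of unity, $p\ge5$. Suppose that
$q_{ii}\ne1$ and $q_{ij}q_{ji}=q_{ii}^{a_{ij}}$ for a Cartan matrix $(a_{ij})$ of
finite type. Then its Nichols algebra has dimension $p^N$, where $N$ is the
number of positive roots.

\begin{thm}\label{thm:JC}
If $V$ is of Jordan--Cartan type $C$, then $\dim\B(V)=p^{2|\Phi^+|}$, where
$\Phi^+$ is the set of positive roots of $C$.
\end{thm}

\begin{proof}
Choose $d_i\in\{1,2,3\}$ such that $b_{ij}=d_ic_{ij}$ is symmetric. After
rescaling the $x_i'$, we may assume that $g_jx_i=x_i+b_{ij}x_i'$.

Let $q\in\mathbb C$ be a primitive $p$th root of unity. Let $M=\bigoplus_iM_i$,
where $M_i$ is the free $\Z[q]$-module on $x_i,x_i'$. Define an automorphism
$\gamma$ of $M$ by
\[
\gamma x_i=q^{-1}x_i+x_i',\qquad\gamma x_i'=qx_i',
\]
and a braiding on $M$ by $u\otimes v\mapsto\gamma^{b_{ij}}v\otimes u$ for
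$u\in M_j$, $v\in M_i$. The homomorphism $\Z[q]\to\kk$, $q\mapsto1$, specializes
this braiding to that of $V$.

Over $\mathbb C$, the operator $\gamma$ has the eigenvalues $q^{\pm1}$ on each
$M_i$. So the braiding is diagonal, with matrix
\[
q_{(j,\eta),(i,\eta')}=q^{\eta' b_{ij}}\qquad(\eta,\eta'=\pm1).
\]
The product of two transposed entries is $q^{2\eta b_{ij}}$ if $\eta=\eta'$, and
is $1$ otherwise. Thus this braiding has Cartan matrix $C\oplus C$, and its
Nichols algebra has dimension $p^{2|\Phi^+|}$. The ranks of the quantum
symmetrizers cannot increase under specialization. Hence
$\dim\B(V)\le p^{2|\Phi^+|}$.

For the reverse inequality, let $\mathfrak s$ be the Lie algebra of the adjoint
semisimple group of type $C$ over $\kk$. Denote its Chevalley generators by
$E_i,F_i$, its simple coroots by $\alpha_i^\vee$, its fundamental coweights by
$\omega_i^\vee$, and its positive part by $\mathfrak n$. Thus
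$\alpha_i^\vee=\sum_jc_{ij}\omega_j^\vee$. Let $y_i,y_i'$ be the basis of $V^*$
dual to $x_i,x_i'$. The assignments
\begin{align*}
x_i&\mapsto E_i, & y_i&\mapsto-\varepsilon d_iF_i, & h_i&\mapsto\omega_i^\vee,\\
x_i'&\mapsto\varepsilon E_i, & y_i'&\mapsto-d_iF_i, &
\nu_i&\mapsto\varepsilon d_i\alpha_i^\vee
\end{align*}
respect the local brackets. They define a homomorphism
$\widetilde\fd\to\mathfrak s\otimes\kk[\varepsilon]/(\varepsilon^2)$.

Since $p\ge5$, the bracket of two root vectors of $\mathfrak s$ is nonzero
whenever the sum of their roots is a root. Hence $L(V)$ maps onto
$\mathfrak n\otimes\kk[\varepsilon]/(\varepsilon^2)$. For the same reason, an
element of $L_m(V)$ with nonzero image has a contraction with nonzero image.
Therefore $\dim\fd_+\ge2|\Phi^+|$, and Proposition \ref{prop:limit} gives
$\dim\B(V)\ge p^{2|\Phi^+|}$.
\end{proof}

The next lemma allows us to adjoin trivial summands.

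\begin{lem}\label{lem:comm}
Let $G_V$ be abelian, and let $V'\subseteq V$ be a $G_V$-graded subspace with
$I_VV\subseteq V'$ and $I_VV'=0$. Define subspaces of $\B(V)$ by $O_1=V'$ and
$O_{m+1}=\ad_c(V)O_m$, and let $\OO$ be the subalgebra they generate. Then $\OO$
is commutative, $G_V$ acts trivially on $\OO$, and $u^p=0$ for all $u\in O_m$.
\end{lem}

\begin{proof}
For $f\in V_g^*$, the operator $\partial=\partial_f^R$ satisfies
$\partial(uv)=u\,\partial(v)+\partial(u)\,(gv)$. We prove the following
statements by induction on $m$:
\begin{enumerate}[label=(\alph*)]
\item $[O_i,O_j]=0$ whenever $i+j\le m$, where $[\ ,\ ]$ is the ordinary
commutator;
\item $G_V$ acts trivially on $O_m$;
\item $\partial O_m\subseteq\OO$ for every such $\partial$.
\end{enumerate}
They are clear for $m=1$. Assume that they hold below $m$. If $u\in O_i$,
$v\in O_j$ and $i+j=m$, then
\[
\partial[u,v]=[u,\partial v]+[\partial u,v]=0,
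\]
because homogeneous elements of $\OO$ of total degree $m-1$ commute. Hence
$[u,v]=0$, which proves (a).

The space $O_m$ is spanned by the elements $w=[x,u]$ with $x\in V$ and
$u\in O_{m-1}$. For $g'\in G_V$ we have $g'w-w=[(g'-1)x,u]$. This vanishes by
(a), since $(g'-1)x\in O_1$, and (b) follows. Finally,
\[
\partial w=[x,\partial u]-(\partial u)\,\bigl((g-1)x\bigr).
\]
The derivation $[x,-]$ maps $O_j$ into $O_{j+1}$ for $j<m$. So both terms lie in
$\OO$, which proves (c).

It follows that every $\partial$ restricts to an ordinary derivation of the
commutative algebra $\OO$. For $u\in O_m$ we get $\partial(u^p)=0$ for all
$\partial$, and hence $u^p=0$.
\end{proof}

\begin{prop}\label{prop:point}
Suppose that $G_V$ is abelian and $I_V^2V=0$. Let $V=U\oplus P$ as
Yetter--Drinfeld modules over $G_V$, where $G_V$ acts trivially on $P$. If
$\B(U)$ is finite-dimensional, then so is $\B(V)$.
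\end{prop}

\begin{proof}
Apply Lemma \ref{lem:comm} with $V'=I_VV+P$. The graded subspace
$K^1=\ad_c(\B(U))P$ is finite-dimensional and lies in $\bigoplus_mO_m$. So the
subalgebra $K$ generated by $K^1$ is commutative and has finitely many nilpotent
generators. It is therefore finite-dimensional.

For $x\in U$ and $u\in K^1$ we have $xu=ux+\ad_c(x)u$. Hence $K\,\B(U)$ is stable
under left multiplication by $U$. It is also stable under left multiplication by
$P$, and it contains $1$. Thus $\B(V)=K\,\B(U)$.
\end{proof}

\section{Answers to Questions \ref{QA} and \ref{QB} for $p\ge5$}\label{sec:answer}

In this last section we combine the preceding results. We first reduce to
commuting supports, using a consequence of the classification in \cite{HV17},
which holds over any field. Let $K$ be a nonabelian group, and let $M,N$ be
finite-dimensional absolutely simple Yetter--Drinfeld modules over $K$. Assume
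that their supports generate $K$ and that $c_{N,M}c_{M,N}\ne\id$. If
$\B(M\oplus N)$ is finite-dimensional, then $\dim M\le4$ and $\dim N\le4$.

\begin{lem}\label{lem:abelian}
If $V$ is a Yetter--Drinfeld module over $G$ and $\dim\B(V)<\infty$, then $G_V$
is abelian.
\end{lem}

\begin{proof}
Suppose that $g,g'$ are noncommuting elements of the support, and let
$K=\langle g,g'\rangle$. They are not conjugate in $K$, since the Frattini
quotient of the noncyclic $p$-group $K$ is not cyclic. Choose simple
Yetter--Drinfeld modules $M,N$ over $K$ inside $V$, supported on the
$K$-conjugacy classes of $g$ and $g'$. Then $\B(M\oplus N)\subseteq\B(V)$. Also
$c_{N,M}c_{M,N}\ne\id$, because $gg'\ne g'g$. But $g$ is not central in $K$, so
$\dim M\ge p\ge5$. This contradicts the result just quoted.
\end{proof}

Suppose that $G_V$ is abelian. If $V=U\oplus P$ as Yetter--Drinfeld modules over
$G_V$, with $\dim P=1$, we say that $U$ is obtained from $V$ by \emph{removing a
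point}. The $p$-group $G_V$ necessarily acts trivially on $P$. We then regard $U$
as a Yetter--Drinfeld module over $G_U$. This group may be smaller than $G_V$, so
new points may appear. Removing points for as long as possible yields a module,
possibly zero, which we call a \emph{core} of $V$.

We can now prove the main theorem.

\begin{thm}\label{thm:main}
Let $\kk$ be an algebraically closed field of characteristic $p\ge5$, and let $V$
be a finite-dimensional Yetter--Drinfeld module over a finite $p$-group. The
following are equivalent.
\begin{enumerate}[label=\rm{(\roman*)}]
\item $\B(V)$ is finite-dimensional.
\item $G_V$ is abelian and $\GK\B(V)<\infty$.
\item $G_V$ is abelian, $I_V^2V=0$, and every core of $V$ is of Jordan--Cartan
type.
\item $G_V$ is abelian, $I_V^2V=0$, and some core of $V$ is of Jordan--Cartan
type.
\end{enumerate}
\end{thm}

\begin{proof}
(i)$\Rightarrow$(ii) follows from Lemma \ref{lem:abelian}, and
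(iii)$\Rightarrow$(iv) is clear.

(ii)$\Rightarrow$(iii) By Proposition \ref{prop:limit}, the graded datum of $V$
is finite. Proposition \ref{prop:square} and \eqref{eq:square} give $I_V^2V=0$.

Let $W$ be a core of $V$. Then $I_W^2W=0$ and $\B(W)\subseteq\B(V)$. So the datum
of $W$ is finite, and its operators are $n_a=g_a-1$. Since no point can be
removed from $W$, Proposition \ref{prop:core} applies. It says precisely that $W$
is of Jordan--Cartan type.

(iv)$\Rightarrow$(i) The given core has a finite-dimensional Nichols algebra by
Theorem \ref{thm:JC}. Every module $U$ met on the way from $V$ to this core
satisfies $I_U^2U=0$. Proposition \ref{prop:point} therefore allows us to restore
the points one at a time.
\end{proof}

\begin{cor}
For $p\ge5$ and $\ell\ge3$, we have $\GK\B(\mathcal V(\ell))=\infty$.
\end{cor}

\begin{proof}
The block $\mathcal V(\ell)$ is a Yetter--Drinfeld module over the cyclic
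$p$-group $\langle g\rangle$, concentrated in degree $g$, and
$(g-1)^2\mathcal V(\ell)\ne0$.
\end{proof}

For the group of order $p$, the classification takes the following form.

\begin{cor}
Let $p\ge5$, and let $V$ be a Yetter--Drinfeld module over a group
$\langle g\rangle$ of order $p$. Then $\B(V)$ is finite-dimensional if and only
if one of the following holds.
\begin{enumerate}[label=\rm{(\arabic*)}]
\item $V$ is concentrated in the trivial degree.
\item $(g-1)^2V=0$, and $g$ acts trivially on $V_{g^i}$ for $1\le i\le p-1$.
\item $g-1$ has rank $1$ on $V$.
\end{enumerate}
\end{cor}

\begin{proof}
In case (1) the group $G_V$ is trivial and the core is zero. So assume that
$G_V=\langle g\rangle$. Then $(g-1)^2V=0$ is necessary, and it holds in cases (2)
and (3). We assume it from now on.

If $g$ acts trivially in all nontrivial degrees, we can remove those components
point by point. The group then becomes trivial, and the core is zero.

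Otherwise the two-dimensional summands in an indecomposable decomposition of $V$
form a core. On this core $g^i-1=i(g-1)$. If it is of Jordan--Cartan type $C$,
then $C$ has rank $1$ modulo $p$, so $C=A_1$ by \eqref{eq:minors}. The core is of
type $A_1$ exactly when (3) holds.
\end{proof}

Finally, we state the consequence for Hopf algebras.

\begin{cor}
Let $p\ge5$. The infinitesimal braidings of the pointed Hopf algebras of
$p$-power dimension over $\kk$ are exactly the modules described in Theorem
\ref{thm:main}. In any such Hopf algebra, the group-like elements $g$ that admit
a $(g,1)$-primitive element outside the coradical commute with one another.
\end{cor}

\begin{proof}
Let $H$ be such a Hopf algebra, with infinitesimal braiding $V$. Its group $G$ of
group-like elements is a $p$-group by the Nichols--Zoeller theorem. Moreover,
$\B(V)\#\kk G$ embeds in the graded Hopf algebra associated with the coradical
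filtration of $H$. So Theorem \ref{thm:main} applies to $V$. The elements $g$ in
the statement form the support of $V$, and hence commute.

Conversely, let $V$ be a module over a finite $p$-group $G$ as in Theorem
\ref{thm:main}. Then $\B(V)\#\kk G$ is pointed with infinitesimal braiding $V$,
and its dimension is a power of $p$ by Proposition \ref{prop:limit}.
\end{proof}

\begin{remark}
(i) Our arguments do not extend to $p=3$. The matrix
$\left(\begin{smallmatrix}2&2\\2&2\end{smallmatrix}\right)$, which provides most
of the contradictions in Section \ref{sec:finite}, is then the Cartan matrix of
type $A_2$.

(ii) The specialization in the proof of Theorem \ref{thm:JC} can also be made
with $q$ an indeterminate. It then shows that, in characteristic zero, a braiding
of Jordan--Cartan type has a Nichols algebra of Gelfand--Kirillov dimension at
most $2|\Phi^+|$. For indecomposable $C$ of rank at least two, this does not
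appear to agree with the treatment of several blocks in \cite{AAH21a}, as we
understand it. No result of that memoir is used in our proofs.
\end{remark}

\end{document}
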